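\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,mathtools,stmaryrd}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The sharp threshold and the fluctuations of quantum diffusion\\ in one-dimensional band matrices}
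\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $N\times N$ Gaussian band matrices of width $W$ studied by Dubova and Yang. We prove that the resolvent exhibits quantum diffusion at the Thouless scale if and only if $W^2/N\to\infty$. No power or logarithm of $N$ is lost. The error is of order $N^2/W^4$, this order is optimal, and the rescaled error is asymptotically Gaussian. The proof combines the flow method with a local resampling argument, which turns Hilbert--Schmidt bounds on blocks of the resolvent into optimal operator norm bounds.
\end{abstract}

\section{Introduction}
A random band matrix is an $N\times N$ Hermitian matrix with independent entries that vanish beyond a distance of order $W$ from the diagonal. Such matrices interpolate between Wigner matrices and the Anderson model. Simulations \cite{CMI} and supersymmetric calculations \cite{FM} predict the following transition in the bulk.
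\begin{itemize}
\item For $W^2\gg N$, a particle diffuses through the whole system and eigenvectors are extended.
\item For $W^2\ll N$, diffusion stops at distance $W^2$ and eigenvectors are localized.
\end{itemize}
For the second regime we refer to \cite{Dr,FZ}. This paper concerns diffusion in the first.

Quantum diffusion was proved for short times by Erd\H{o}s and Knowles \cite{EK}. Its formulation through the resolvent comes from \cite{EKYY}, where the Thouless scale $\eta\asymp W^2/N^2$ was reached for $W\gg N^{4/5}$. Delocalization was then extended to $W\gg N^{3/4}$ \cite{BYY,BYYY}. Dubova and Yang \cite{DY} brought the flow method of \cite{vSW} to this problem. They proved quantum diffusion at the Thouless scale for $W\geq N^{8/11+\varepsilon}$, with error $N^{\varepsilon}W^{-7/4}\eta^{-3/2}$. Yau and Yin \cite{YY} reached $W\geq N^{1/2+\varepsilon}$, with error $N^{\varepsilon}N^2/W^4$, for a block model. Erd\H{o}s and Riabov \cite{ER} did so for general profiles and entry distributions; see also \cite{FYY}.

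The factors $N^{\varepsilon}$ in these results leave out band widths such as $W^2=N\log\log N$. Ghosal and Remy \cite{GR} recently proved quantum unique ergodicity for a block model whenever $W^2/N\to\infty$, and they identified the critical limit of its eigenvalues and eigenvectors. Their proof uses the exact unitary invariance of that model.

We prove quantum diffusion for the model of \cite{DY} under the sole condition $W^2/N\to\infty$, and we show that this condition is necessary. We also find the order of the error up to constants, and prove that the error has Gaussian fluctuations.

Several ideas are borrowed. The flow and its Duhamel formula are those of \cite{DY}. Resolvent loops, and the use of the Ward identity to remove their slowest mode, are from \cite{YY}. Lai and Yang \cite{LY}, working in two dimensions, closed the flow at loops of length two by means of Schatten norms of resolvent blocks. An induction on scales in which the number of moments decreases was used for Wigner matrices in \cite{CMS}. Two further ingredients remove all losses. The first is an operator norm bound (Lemmas \ref{lem:bm} and \ref{lem:apriori}) that is derived afresh at each scale, so that constants do not accumulate. It was suggested by the free-probability estimates of \cite{HKS}. The second is an exact cancellation in the Duhamel formula (Lemma \ref{lem:cancel}), which makes the contributions of the scales summable.

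\section{Main results}
Indices lie in $\Z/N\Z$, and $|x-y|$ is the periodic distance. Let $1\leq W\leq N$ and fix $C_0\geq2$. Let $S^{1/2}$ be a stochastic matrix whose entries depend only on $|x-y|$, and let $S$ be its square. We assume
\begin{equation}\label{eq:model}
S^{1/2}_{xy}\leq C_0W^{-1}\mathbf 1[|x-y|\leq C_0W],\qquad S_{xy}\geq (C_0W)^{-1}\mathbf 1[|x-y|\leq W/C_0].
\end{equation}
In the model of \cite{DY}, this holds for large $W$ as soon as the density defining $S^{1/2}$ is Riemann integrable. Let $H$ be the centered Hermitian Gaussian matrix with $\E H_{xy}H_{x'y'}=S_{xy}\delta_{xy'}\delta_{yx'}$.

Fix $\kappa>0$. We always take $z=E+i\eta$ with $|E|\leq2-\kappa$ and $0<\eta\leq1$. Put $G(z)=(H-z)^{-1}$, and let $m(z)$ be the solution of $z=-m(z)-m(z)^{-1}$ with positive imaginary part. The large parameter of the paper is
\[
M:=\min\{W\sqrt\eta,\ N\eta\}.
\]
At the Thouless scale, $M\asymp W^2/N$. We write $\|X\|_p=(\E|X|^p)^{1/p}$. Constants, including those in $\lesssim$ and $\asymp$, depend only on $C_0$ and $\kappa$ unless we say otherwise.

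\subsection{Quantum diffusion}
As in \cite{DY}, the $T$-matrix and the diffusion profile are
\[
T_{ab}:=\sum_{x,y}S^{1/2}_{ax}|G_{xy}|^2S^{1/2}_{yb},\qquad \Theta:=\frac{|m(z)|^2S}{1-|m(z)|^2S}.
\]
The largest entries of $\Theta$ have order $M^{-1}$.

\begin{theorem}\label{thm:qd}
There are $c,C>0$ such that, if $N\leq W^2$, $M\geq C$ and $2\leq p\leq M^c$, then
\[
\max_{a,b}\|T_{ab}-\Theta_{ab}\|_p\leq C\sqrt p\,M^{-2}.
\]
\end{theorem}

At the Thouless scale the hypothesis is only that $W^2/N$ exceeds a constant, and the error is $N^2/W^4\asymp W^{-2}\eta^{-1}$. If $M\geq(\log N)^{2/c}$, the choice $p\asymp\log N$ gives $\max_{a,b}|T_{ab}-\Theta_{ab}|\leq C_D\sqrt{\log N}M^{-2}$ with probability $1-N^{-D}$, for any $D$ and large $N$. This contains the estimate of \cite{DY}. The next two results show that neither the hypothesis nor the error can be improved at this scale.

\begin{theorem}\label{thm:iff}
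Let $N\to\infty$, with $E$ fixed, $1\leq W\leq N$ and $\eta\asymp W^2/N^2$. Then
\[
\frac{\sum_{a,b}|T_{ab}-\Theta_{ab}|}{\sum_{a,b}\Theta_{ab}}\to0\ \text{ in probability}\qquad\text{if and only if}\qquad \frac{W^2}{N}\to\infty.
\]
\end{theorem}

\begin{theorem}\label{thm:clt}
Take any sequence of parameters with $N\leq W^2$ and $M\to\infty$. Let $c_{ab}$ be deterministic real numbers with $\sum_{a,b}|c_{ab}|=\mathrm O(1)$, and put $\xi:=M^2\sum_{a,b}c_{ab}(T_{ab}-\Theta_{ab})$. Then
\[
\E e^{i\xi}-e^{-\E\xi^2/2}\to0.
\]
If also $\eta\to0$, $\eta=\mathrm O(W^2/N^2)$ and $c_{ab}\equiv N^{-2}$, then $\liminf\E\xi^2>0$.
\end{theorem}

Thus any fixed number of entries of $M^2(T-\Theta)$ are asymptotically centered and jointly Gaussian. In the setting of the last assertion, $M^2\max_{a,b}|T_{ab}-\Theta_{ab}|$ is bounded away from zero in probability.

\begin{rem}
In Theorem \ref{thm:qd} the maximum is outside the norm. We do not claim that it can be moved inside at no cost. We also do not compute the covariance in Theorem \ref{thm:clt}.
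\end{rem}

\subsection{Local law and eigenvector delocalization}
Let $P_a$ be the diagonal matrix with entries $(S^{1/2}_{ax})_x$. Then $\Tr P_a=1$, $\sum_aP_a=\Id$ and $T_{ab}=\Tr(P_aGP_bG^*)$.

\begin{theorem}\label{thm:ll}
In the setting of Theorem \ref{thm:qd}, we have $\max_a\|\Tr(P_aG)-m(z)\|_p\leq C\sqrt p\,M^{-1}$.
\end{theorem}

\begin{corollary}\label{cor:que}
Let $\mathbf u_\alpha$ be orthonormal eigenvectors of $H$, with eigenvalues $\lambda_\alpha$. If $W^2/N$ exceeds a large constant, then for every $a$,
\[
\E\,\frac1N\sum_{\alpha:\,|\lambda_\alpha|\leq2-\kappa}\big|N\langle\mathbf u_\alpha,P_a\mathbf u_\alpha\rangle-1\big|^2\lesssim\frac{\sqrt N}{W}.
\]
\end{corollary}

For the block model, \cite{GR} obtains a better rate, and at each fixed rank. Corollary \ref{cor:que} reaches the same threshold for profiles with no block structure.

\subsection{Outline for the rest of the paper}
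Section \ref{sec:flow} proves Theorems \ref{thm:qd} and \ref{thm:ll} and Corollary \ref{cor:que}, assuming Proposition \ref{prop:key}. That proposition is proved in Section \ref{sec:drift}. Section \ref{sec:ref} proves Theorems \ref{thm:iff} and \ref{thm:clt}. The deterministic estimates are in Appendix \ref{sec:aux}. We assume $N\leq W^2$ everywhere except in Section \ref{sec:conv}.

\section{The SDE flow}\label{sec:flow}
Let $H_t$ be the Hermitian Brownian motion with $H_0=0$ and $H_1\overset{d}{=}H$. Fix $m\in\mathbb C$ with $|m|=1$ and $\im m\gtrsim1$. For $0\leq t<1$, set
\begin{gather*}
w_t:=-m^{-1}-tm,\qquad G_t:=(H_t-w_t)^{-1},\qquad \sigma_t:=1-t,\qquad \eta_t:=\im w_t=\sigma_t\im m,\\
\ell_t:=\min\{W\sigma_t^{-1/2},N\},\qquad M_t:=\ell_t\sigma_t.
\end{gather*}
The point $z_t:=w_t/\sqrt t$ satisfies $m(z_t)=\sqrt t\,m$ and $G(z_t)\overset{d}{=}\sqrt t\,G_t$. Every $z$ under consideration has this form, with $t\asymp1$, $\sigma_t\asymp\eta$ and $M_t\asymp M$. We drop the time index when it is clear. For $s\leq t$ with $M_t\geq1$, and for fixed $\alpha>0$,
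\begin{equation}\label{eq:scales}
\Big(\frac{\sigma_s}{\sigma_t}\Big)^{1/2}\leq\frac{M_s}{M_t}\leq\frac{\sigma_s}{\sigma_t},\qquad\int_0^t\frac{ds}{\sigma_sM_s^{\alpha}}\lesssim M_t^{-\alpha},\qquad N\leq\ell_tM_t=\frac{M_t^2}{\sigma_t}.
\end{equation}
The last inequality is our only use of $N\leq W^2$. With $G=G_t$, define
\begin{gather*}
D_a:=\Tr(P_aG)-m,\qquad T_{ab}:=\Tr(P_aGP_bG^*),\qquad T^+_{ab}:=\Tr(P_aGP_bG),\qquad\widetilde T_{ab}:=T_{ab}+T_{ba},\\
\Theta_t:=\frac{S}{1-tS},\qquad\Theta_t^+:=\frac{m^2S}{1-tm^2S},\qquad\cE:=T-\Theta,\qquad\cE^+:=T^+-\Theta^+.
\end{gather*}
Then $D$, $\cE$ and $\cE^+$ vanish at $t=0$. Entrywise, $|T^+|\leq\widetilde T$ and $|\Theta^+|\leq\Theta$. The rows of $\Theta_t$ sum to $\sigma_t^{-1}$, so the Ward identity $GG^*=(G-G^*)/(2i\eta_t)$ gives
\begin{equation}\label{eq:ward}
\sum_b\cE_{ab}=\sum_b\cE_{ba}=e_a,\qquad\text{where } e_a:=\eta_t^{-1}\im D_a.
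\end{equation}

A \emph{loop} of length $n$ is a trace $\cL=\Tr(G_1P_{a_1}\cdots G_nP_{a_n})$ in which each $G_i$ is $G$ or $G^*$. For any matrix $Y$ we have $dH\,Y\,dH=\sum_u\Tr(P_uY)P_u\,dt$. The quadratic variation of $\Tr(Y\,dH)$ has rate $\sum_u\|P_u^{1/2}YP_u^{1/2}\|_\HS^2$. By It\^o's formula,
\begin{gather}
dG=G\,dJ\,G,\qquad dJ:=-dH+\sum_uD_uP_u\,dt,\nonumber\\
d\cL=d\cM+\Omega\,dt+\sum_{i<j}\sum_u\Tr(P_uG_iP_{a_i}\cdots P_{a_{j-1}}G_j)\Tr(P_uG_jP_{a_j}\cdots P_{a_{i-1}}G_i)\,dt.\label{eq:loop}
\end{gather}
Indices are cyclic. The martingale $d\cM$ and the drift $\Omega\,dt$ collect the terms that are linear in $dJ$ or $dJ^*$. We write $q^2$ for the rate of the quadratic variation of $\cM$. Let $dX$ and $dX^+$ be the matrices $d\cM+\Omega\,dt$ for the loops $T_{ab}$ and $T^+_{ab}$, and let $\cM^1_a$ be the martingale for $D_a$. In particular,
\begin{equation}\label{eq:sde}
dD=T^+D\,dt+d\cM^1,\qquad d\cE=(T\cE+\cE\Theta)dt+dX,\qquad dX_{ab}=2\re\Tr(dJ\,GP_bG^*P_aG).
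\end{equation}
The matrix $U_{s,t}:=\Id+(t-s)\Theta_t$ satisfies $\partial_sU_{s,t}=-\Theta_t=-\Theta_sU_{s,t}$. Define $U^+_{s,t}$ in the same way from $\Theta^+$. Then
\begin{align}
\cE_t&=U_{s,t}\cE_sU_{s,t}+\int_s^tU_{r,t}(\cE_r^2\,dr+dX_r)U_{r,t},\label{eq:duh}\\
D_t&=U^+_{s,t}D_s+\int_s^tU^+_{r,t}(\cE_r^+D_r\,dr+d\cM^1_r).\label{eq:duhD}
\end{align}
Both equations for $\cE$ remain true if a superscript $+$ is put on every matrix.

\subsection{Induction on scales}
Fix the numerical constants $\delta=1/100$, $\nu=10^4$, $B=10^6$, $A=10^{10}$ and $K=A^{12/\delta}$. Put
\[
t^-:=\max\{0,1-K\sigma_t\},\qquad p_j=p_j(t):=A^jM_t^{\delta},\qquad(\omega_t)_{ab}:=(|a-b|/\ell_t)^{\nu}.
\]
If $t^->0$, then $p_0(t^-)\geq p_6(t)$ by \eqref{eq:scales}. This surplus of moments at the earlier scale pays for all uses of H\"older's inequality. For a random matrix $f$, let $\av{f}_p:=(N^{-2}\sum_{a,b}\E|f_{ab}|^p)^{1/p}$. We write $\odot$ for the entrywise product.

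An \emph{elementary interval} $I$ consists of $n_0:=\lceil W/C_0\rceil$ consecutive sites. We let $G_{II}$ be the corresponding block of $G$, and put $D_I:=n_0^{-1}\Tr G_{II}-m$. The statement to be propagated is the following, with $p=p_0(t)$:
\begin{equation}\tag{$\mathrm H_t$}
\|D_a\|_p+\|D_I\|_p\leq M^{\delta-1},\quad\|\cE_{ab}\|_p+\|\cE^+_{ab}\|_p\leq M^{\delta-2}\quad\text{for all }a,b,I;\qquad\av{\omega_t\odot\cE_t}_p\leq1.
\end{equation}
Let $M_0$ be a large constant. Call $t$ \emph{admissible} if $M_t\geq M_0$ and $(\mathrm H_r)$ holds for all $r\leq t^-$. Every time $r$ before an admissible time $t$ is admissible, and $p_j(r)\geq p_j(t)$.

\begin{theorem}\label{thm:ind}
If $M_0$ is large enough, then every $t$ with $M_t\geq M_0$ is admissible and satisfies $(\mathrm H_t)$.
\end{theorem}

We cannot afford a union bound over sites. The next lemma replaces it. Call an event \emph{$j$-rare} if its indicator has $L^{4p_{j-1}}$ norm $\lesssim M^{-B}$. By Markov's inequality, if $\|Y\|_{p_j}\lesssim y$, then $\{|Y|>M^\delta y\}$ is $j$-rare.

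\begin{lemma}\label{lem:schur}
Let $\cK$ be a random matrix with nonnegative entries and $\max_{a,b}\|\cK_{ab}\|_{p_j}\lesssim1$. Suppose that each row sum and each column sum is at most $\lambda$, outside a $j$-rare event that may depend on the row or column. Then, for $2\leq p\leq p_{j-1}$ and any random matrix $f$,
\[
\av{\cK f}_p+\av{f\cK}_p\lesssim\lambda\av{f}_p+\sigma^{-1}M^{2-B}\av{f}_{2p}.
\]
\end{lemma}
\begin{proof}
Replace by zero the rows and columns whose sums exceed $\lambda$. The resulting matrix and its transpose have norm at most $\lambda$ on $\ell^p$, by the Schur test. The part $\cK'$ that was removed satisfies $\av{\cK'}_{2p}\lesssim M^{-B}$. It contributes at most $2N\av{\cK'}_{2p}\av f_{2p}$, and we conclude by \eqref{eq:scales}.
\end{proof}

The law of the flow is translation invariant. So the lemma also bounds each entry of $\cK f$ for vectors such as $f=(|D_u|)_u$: regard $f$ as a matrix with equal columns. Moreover, $(N/\ell)^{1/p}\lesssim1$ for $p\geq p_0$. For such $p$, and for a matrix $f$ with translation invariant law, H\"older's inequality therefore gives
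\begin{equation}\label{eq:sum}
\sum_{|d|\leq\rho}\|f_{0d}\|_p^i\lesssim\rho\,\av{f}_p^i\qquad(\rho\geq\ell,\ i=1,2).
\end{equation}

\subsection{Basic Green's function estimates}
We begin with a fact about one GUE block. In this subsection $\langle\cdot\rangle$ is the normalized trace.

\begin{lemma}\label{lem:bm}
There are absolute constants $c_0,k_0>0$ with the following property. Let $\cG_0$ be a deterministic invertible $n\times n$ matrix with $\|\cG_0\|_\op\leq\Lambda$ and $\langle|\cG_0|^2\rangle\leq\mu$. Suppose that $\tau\mu\leq c_0$ and $k:=n\mu/\Lambda^2\geq k_0$. Let $\mathsf B_\tau$ be a GUE matrix with entries of variance $\tau/n$. With probability at least $1-e^{-\sqrt k}$,
\[
\|(\cG_0^{-1}+\mathsf B_\tau+\zeta)^{-1}\|_\op\leq20\Lambda\qquad\text{whenever }|\zeta-\tau\langle\cG_0\rangle|\leq(100\Lambda)^{-1}.
\]
\end{lemma}
\begin{proof}
Realize $\mathsf B_u$, $u\leq\tau$, as a Brownian motion. Put $\cG_u=(\cG_0^{-1}+\mathsf B_u+\zeta_u)^{-1}$, where $\zeta_u=\int_0^u\langle\cG_v\rangle dv$. This is defined as long as $\cG_u$ stays bounded, and $d\cG=-\cG\,d\mathsf B\,\cG$. Set
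\[
\mu_j:=\langle|\cG_u|^j\rangle,\qquad b_j:=8\mu j^{-2}(2\Lambda)^{j-2}e^{C_1j\mu u},\qquad c_0:=(2C_1)^{-1},
\]
with $C_1$ to be chosen. Let $j_*\in[\log k,\log k+2]$ be even. Initially $\mu_j\leq b_j/2$ for even $j$. Stop the process when $\mu_j=b_j$ for some even $j\in[2,j_*]$. Until then, $\mu_j\leq2b_j$ for all $2\leq j\leq j_*$ by Cauchy--Schwarz, and $\|\cG\|_\op\leq(nb_{j_*})^{1/j_*}\leq9\Lambda$.

For even $j\leq j_*$, It\^o's formula and H\"older's inequality for traces bound the drift of $\mu_j$ by
\[
\frac j2\sum_{i=1}^{j-1}\mu_{i+1}\mu_{j-i+1}\leq C_2\,j\mu\,e^{2C_1\mu u}b_j\leq eC_2\,j\mu\,b_j.
\]
Here $C_2$ is absolute, because $\sum_i(i+1)^{-2}(j-i+1)^{-2}\lesssim j^{-2}$. Take $C_1=4eC_2$. Then $\mu_j/b_j$ has negative drift whenever it lies in $[\frac12,1]$. The quadratic variation of $\mu_j$ has rate at most $j^2n^{-2}\mu_{2j+2}\leq j^2n^{-1}\mu_j^2\|\cG\|_\op^2$. So the martingale part of $\mu_j/b_j$ has total quadratic variation at most $81j_*^2c_0/k$. For the process to stop, one of these martingales must oscillate by $\frac12$. This has probability at most $2j_*e^{-ck/j_*^2}$.

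The stopped martingale $\tau\Lambda\langle\cG_u\rangle$ has quadratic variation $\lesssim\tau^3\Lambda^4\mu/n^2\lesssim k^{-2}$. Hence $|\zeta_\tau-\tau\langle\cG_0\rangle|\leq(100\Lambda)^{-1}$ outside a further event of probability $4e^{-ck^2}$. A Neumann series in $\zeta-\zeta_\tau$ finishes the proof.
\end{proof}

Write $G_{[ab]}:=P_a^{1/2}GP_b^{1/2}$ and $\Lambda_a:=\|P_a^{1/2}|G|P_a^{1/2}\|_\op$. Since $G$ is normal,
\begin{equation}\label{eq:blocks}
\|G_{[ab]}\|_\HS^2=T_{ab},\qquad\Gamma_{ab}:=\|G_{[ab]}\|_\op^2\leq\min\{T_{ab},\Lambda_a\Lambda_b\},\qquad\|P_a^{1/2}G\|_\op^2\leq\Lambda_a/\eta_t.
\end{equation}

\begin{lemma}\label{lem:apriori}
At an admissible time, $\|T_{ab}\|_{p_6}\lesssim M^{-1}$, $\|D_a\|_{p_6}\lesssim1$ and $\|\Lambda_a\|_{p_5}\lesssim M^{-1}$. Moreover, Lemma \ref{lem:schur} applies to $\widetilde T$ with $j=6$ and $\lambda\asymp\sigma^{-1}$.
\end{lemma}
\begin{proof}
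If $K\sigma_t>\frac12$, then $\|G_t\|_\op\lesssim1$ and $M\asymp W$, so all the bounds hold deterministically. Otherwise $s:=t^-\geq\frac12$. The claims concern only the law at time $t$. We may therefore work with $G=G(z_t)$ and $G'=G(z_s)$, built from the same matrix $H$.

We have $|z_t-z_s|\lesssim\im z_s\asymp\im z_t$. Hence $\im G\asymp\im G'$ and $|G-G'|\lesssim\im G'$ as functions of $H$. H\"older's inequality for Schatten norms then gives
\[
T_{ab}(z_t)\lesssim T_{ab}(z_s)+\|(\im G')_{[aa]}\|_\HS\|(\im G')_{[bb]}\|_\HS\lesssim(T_{ab}+T_{aa}+T_{bb})(z_s).
\]
Also $|\Tr P_aG|\lesssim|\Tr P_aG'|$. With $(\mathrm H_s)$, Lemma \ref{lem:theta} and \eqref{eq:ward}, this proves every claim except the one about $\Lambda_a$.

Let $I$ be elementary. Then $\|G_{II}\|_\HS^2\leq\sum T_{ab}(z_t)$, where $a,b$ range over the $C_0W$-neighborhood of $I$. So the same comparisons show that, for some constant $\beta$ and outside a $6$-rare event,
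\begin{equation}\label{eq:good}
\im\langle G_{II}\rangle\geq\beta^{-1},\qquad|\langle G_{II}\rangle|\leq\beta,\qquad\langle|G_{II}|^2\rangle\leq\beta W/M.
\end{equation}
By \eqref{eq:model}, $H$ is the sum of a GUE matrix $V$ on $I$, with entries of variance $C_0^{-2}/n_0$, and an independent matrix. The Schur complement formula gives $G_{II}=(V+Y)^{-1}$, where $Y$ is independent of $V$ and $\im Y<0$. Let $\tau=\varepsilon M/W$, with $\varepsilon$ a small constant. Put
\[
\widehat V:=(1-C_0^2\tau)^{1/2}V,\qquad\zeta:=\tau\langle G_{II}\rangle,\qquad\cG_0:=(\widehat V+Y-\zeta)^{-1}.
\]
If $\mathsf B_\tau$ is independent of $V$ and $Y$, then $(\cG_0^{-1}+\mathsf B_\tau+\zeta)^{-1}$ has the same law as $G_{II}$.

Suppose that \eqref{eq:good} holds and that $\|V\|_\op\leq3$. The latter fails with probability at most $e^{-cW}$. Then $\|\cG_0\|_\op\leq\Lambda:=\beta/\tau$. In the identity $\cG_0=G_{II}-\cG_0(\widehat V-V-\zeta)G_{II}$, the middle factor has norm $\lesssim\tau$. Therefore, with constants independent of $\varepsilon$,
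\[
\langle|\cG_0|^2\rangle\leq\mu:=CW/M,\qquad|\langle\cG_0\rangle-\langle G_{II}\rangle|\lesssim\tau W/M=\varepsilon.
\]
For small $\varepsilon$, Lemma \ref{lem:bm} applies conditionally on $V$ and $Y$, with $k\asymp M$. Thus $\|G_{II}\|_\op\lesssim W/M$ outside a $6$-rare event. On that event we use the Hilbert--Schmidt norm, which is $\lesssim W$ in $L^{p_6}$. It follows that $\|G_{II}\|_\op$ is $\lesssim W/M$ in $L^{p_5}$.

Now $P_a$ is bounded by $C_0/W$ times a sum of $\mathrm O(1)$ projections onto elementary intervals. Hence $\|(\im G)_{[aa]}\|_\op$ is $\lesssim M^{-1}$ in $L^{p_5}$. The same holds at the earlier times $t_j=1-2^j\sigma_t\geq\frac12$, $j\geq0$. As functions of $H$, we have $|G(z_t)|\lesssim1+\sum_j\im G(z_{t_j})$. Indeed, at an eigenvalue $\lambda$ near $z_t$, use the term with $2^j\sigma_t\asymp|\lambda-z_t|$. So $\|\Lambda_a\|_{p_5}\lesssim W^{-1}+\sum_jM_{t_j}^{-1}\lesssim M^{-1}$.
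\end{proof}

\begin{corollary}\label{cor:noise}
At an admissible time, every loop of length $n\leq6$ satisfies, for $2\leq p\leq p_4$,
\[
\|q\|_p\lesssim\sigma^{-1/2}M^{-n},\qquad\|\Omega\|_p\lesssim\sigma^{-1}M^{1-n}(\|D_a\|_{2p}+M^{-1}).
\]
For $n=1$ we may replace $2p$ by $p$. The bounds for $n=1$ also hold for the equation of $D_I$.
\end{corollary}
\begin{proof}
Each term of $d\cM+\Omega\,dt$ is $\Tr(dJ\,Y)$ or $\Tr(dJ^*\,Y)$, where $P_u^{1/2}YP_u^{1/2}$ is a product of $n+1$ blocks. Only the two end blocks involve $u$. For $q^2$, take the Hilbert--Schmidt norm of one end block and the operator norm of the others. This gives $\sum_u\widetilde T_{a_iu}\Lambda_u$ times $2n-1$ factors $\Lambda_{a_j}$. For $\Omega$, take the Hilbert--Schmidt norm of both end blocks. This gives sums $\sum_u\widetilde T_{a_iu}|D_u|$ times $2n-2$ factors $\Lambda_{a_j}^{1/2}$. Now apply Lemmas \ref{lem:schur} and \ref{lem:apriori}. For $D_I$, write the projection onto $I$ as $\Pi_I=\sum_aP_a^{1/2}\Pi_IP_a^{1/2}$, a sum with $\mathrm O(W)$ nonzero terms.
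\end{proof}

\subsection{Estimates over one scale}
In this subsection $t$ is admissible and $s=t^-$. On $[s,t]$, which has length $\lesssim\sigma_t$, the quantities $\sigma$, $\ell$ and $M$ change by bounded factors. We use the Burkholder--Davis--Gundy (BDG) inequality for continuous martingales, whose constant is $\mathrm O(\sqrt p)$.

\begin{lemma}\label{lem:weak}
On $[s,t]$ we have $\|D_a\|_{p_4}\lesssim M^{\delta-1}$ and $\av{\cE}_{p_3}+\av{\cE^+}_{p_3}\lesssim M^{\delta-2}$. Moreover, Lemma \ref{lem:schur} applies to $(|\cE_{ab}|)$ and to $\Gamma$, with $j=3$ and $\lambda=\sigma^{-1}M^{-1/3}$.
\end{lemma}
\begin{proof}
Note that $\sqrt{p_4}\lesssim M^\delta$. By $(\mathrm H_s)$, BDG and Corollary \ref{cor:noise}, the function $y(r)=\|D_{r,a}\|_{p_4}$ satisfies $y(r)\lesssim M^{\delta-1}+\sigma^{-1}\int_s^ry$. Gr\"onwall's inequality gives the first bound. Next apply Lemma \ref{lem:schur} to $T\cE+\cE\Theta$ in \eqref{eq:sde}. We find that $y(r)=\av{\cE_r}_{p_3}$ satisfies $y(r)\lesssim M^{\delta-2}+\sigma^{-1}\int_s^ry$. This gives the bound for $\cE$, and $\cE^+$ is treated identically.

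Call $u$ near if $|u-a|\leq M^{1/2}\ell$, and far otherwise. By \eqref{eq:sum} and \eqref{eq:blocks}, the sum of $|\cE_{au}|+\Gamma_{au}$ over near $u$ is $\lesssim\sigma^{-1}M^{\delta-1/2}$ in $L^{p_3}$. By \eqref{eq:ward},
\[
\sum_{\rm far}T_{au}=e_a+\sum_{\rm far}\Theta_{au}-\sum_{\rm near}\cE_{au}.
\]
By Lemma \ref{lem:theta}, this obeys the same bound. So does the far sum of $|\cE_{au}|+\Gamma_{au}\leq2T_{au}+\Theta_{au}$. Columns are handled in the same way, and Markov's inequality gives the last claim.
\end{proof}

\begin{lemma}\label{lem:decay}
We have $\av{\omega_t\odot\cE_t}_{p_2}\leq1$.
\end{lemma}
\begin{proof}
If $\ell_t=N$, then $\omega_t\leq1$ and Lemma \ref{lem:weak} suffices. Assume $\ell_t<N$. Put $p=p_2$, $\omega=\omega_t$ and $y=\sup_{r\in[s,t]}\av{\omega\odot\cE_r}_p<\infty$. Note that $\omega\leq M^\nu$, so every error carrying the factor $M^{-B}$ is negligible. Either $s=0$ or $\omega=K^{-\nu/2}\omega_s$. In both cases $\av{\omega\odot\cE_s}_p\leq K^{-\nu/2}$.

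A propagator $U$ between two times of $[s,t]$ has row sums at most $K$. By Lemma \ref{lem:theta}, $\omega\odot U$ has row sums $\mathrm O(1)$. Since $\omega_{ab}\leq3^\nu(\omega_{aa'}+\omega_{a'b'}+\omega_{b'b})$,
\begin{equation}\label{eq:UfU}
\av{\omega\odot(UfU)}_p\leq3^\nu K^2\av{\omega\odot f}_p+C\av{f}_p.
\end{equation}
We now bound the sources in \eqref{eq:duh}. From $\omega_{ab}\lesssim\omega_{au}+\omega_{ub}$ and Lemma \ref{lem:weak} we get $\av{(1+\omega)\odot\cE^2}_p\lesssim\sigma^{-1}M^{-1/3}(1+y)$. For $dX$, define with the trace norm
\[
Q_{ab}^2:=\sum_u\|G_{[ub]}(G_{[ab]})^*G_{[au]}\|_{\rm tr}^2\leq T_{ab}\sum_u\min\{T_{au}\Gamma_{ub},\ \Gamma_{au}T_{ub}\}.
\]
With $f=\omega\odot T$, this gives $\omega_{ab}^2Q_{ab}^2\lesssim f_{ab}(f\Gamma+\Gamma f)_{ab}$. Since $\av f_p\lesssim1+y$, Cauchy--Schwarz and Lemma \ref{lem:weak} yield
\[
\av{\omega\odot Q}_p\lesssim\sigma^{-1/2}M^{-1/6}(1+y).
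\]
By \eqref{eq:sde}, $q_{ab}\leq2Q_{ab}$ and $|\Omega_{ab}|\leq2(\sum_u|D_u|^2)^{1/2}Q_{ab}$. By \eqref{eq:scales} and Lemma \ref{lem:weak}, the square root is at most $\sigma^{-1/2}M^{2\delta}$ outside a $4$-rare event. On that event, and for the unweighted norms of $q$ and $\Omega$, we use Corollary \ref{cor:noise}. The quadratic variation of $(U\,d\cM\,U)_{ab}$ has rate at most $(UqU)_{ab}^2$. So \eqref{eq:duh}, \eqref{eq:UfU} and BDG give
\[
y\leq3^\nu K^{2-\nu/2}+CM^{-1/10}(1+y).
\]
The first term is below $\frac12$. Hence $y\leq1$ if $M_0$ is large.
\end{proof}

Put $\varepsilon_d:=\|\cE_{0d}\|_{p_2}+\|\cE_{d0}\|_{p_2}+\|\cE^+_{0d}\|_{p_2}$. At every admissible time,
\begin{equation}\label{eq:sums}
\sum_d\Big(1+\frac{|d|}{\ell}\Big)^{50}\varepsilon_d\lesssim\frac{M^{-0.9}}{\sigma},\qquad\sum_d\varepsilon_d^2\lesssim\frac{M^{-2.9}}{\sigma},\qquad\sum_d\Big(1+\frac{|d|}{\ell}\Big)^{50}\|\widetilde T_{0d}\|_{p_2}\lesssim\frac1\sigma.
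\end{equation}
For the first two bounds, apply \eqref{eq:sum} with Lemma \ref{lem:weak} on $|d|\leq M^{2/\nu}\ell$, and with Lemma \ref{lem:decay} on dyadic shells beyond that distance. On the shells, use $|\cE^+_{ab}|\leq|\cE_{ab}|+|\cE_{ba}|+3\Theta_{ab}$. The third bound follows from the first and Lemma \ref{lem:theta}.

\subsection{Proof of Theorems \ref{thm:ind}, \ref{thm:qd} and \ref{thm:ll}}
We now obtain bounds of the optimal order by integrating from time $0$.

\begin{lemma}\label{lem:sharp}
At an admissible time, $\|D_a\|_p\lesssim\sqrt p\,M^{-1}$ for $2\leq p\leq p_1$. For $2\leq p\leq p_0$, we also have $\|D_I\|_p\lesssim\sqrt p\,M^{-1}$ and $\|\cE^+_{ab}\|_p\lesssim\sqrt p\,M^{-2}$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:stable}, $U^+$ has bounded absolute row sums. By \eqref{eq:sums} and Lemma \ref{lem:weak}, $\|(\cE^+D)_a\|_{p_1}\lesssim\sigma^{-1}M^{-1.8}$. The first claim follows from \eqref{eq:duhD} with $s=0$, BDG, Corollary \ref{cor:noise} and \eqref{eq:scales}. With this bound, Corollary \ref{cor:noise} gives $\|\Omega\|_p\lesssim\sqrt p\,\sigma^{-1}M^{-n}$ for $p\leq p_0$. Integrating the equation for $D_I$ proves the second claim. The third follows from \eqref{eq:duh} for $\cE^+$, since the entries of $(\cE^+)^2$ are $\lesssim\sigma^{-1}M^{-2.9}$ in $L^p$ by \eqref{eq:sums}.
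\end{proof}

This argument fails for $\cE$, because the rows of $U_{s,t}$ sum to $\sigma_s/\sigma_t$. The conclusion is nevertheless true.

\begin{prop}\label{prop:key}
At an admissible time, $\|\cE_{ab}\|_p\lesssim\sqrt p\,M^{-2}$ for $2\leq p\leq p_0$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:ind}, \ref{thm:qd} and \ref{thm:ll}]
We have $\sqrt{p_0}=M^{\delta/2}$. So for large $M_0$, Lemmas \ref{lem:decay} and \ref{lem:sharp} and Proposition \ref{prop:key} show that every admissible $t$ satisfies $(\mathrm H_t)$. Since $(\mathrm H_0)$ is trivial, induction over the intervals $[0,1-K^{-j}]$ proves Theorem \ref{thm:ind}. Hence Lemma \ref{lem:sharp} and Proposition \ref{prop:key} hold whenever $M_t\geq M_0$. Theorems \ref{thm:qd} and \ref{thm:ll} follow with $c=\delta/2$, since $T(z_t)-\Theta(z_t)\overset d=t\cE_t$ and $\Tr(P_aG(z_t))-m(z_t)\overset d=\sqrt tD_a$.
\end{proof}

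\begin{proof}[Proof of Corollary \ref{cor:que}]
Take $\eta=WN^{-3/2}$, so that $M=W/\sqrt N$. Write $F:=P_a-N^{-1}\Id=\sum_bv_bP_b$, with $v_b=\delta_{ab}-N^{-1}$. By \eqref{eq:fourier}, $\langle v,\Theta v\rangle\lesssim N/W^2$. By Lemma \ref{lem:stable}, $|\Theta^+_{bb'}|\lesssim W^{-1}\leq N/W^2$. Therefore
\[
\E\Tr(\im G\,F\im G\,F)=\tfrac t2\,\E\langle v,(T_t-\re T_t^+)v\rangle\lesssim N/W^2+M^{-2}\lesssim N/W^2.
\]
The trace is at least $(2\eta)^{-2}\sum_{|\lambda_\alpha-E|\leq\eta}\langle\mathbf u_\alpha,F\mathbf u_\alpha\rangle^2$. Sum over $\mathrm O(\eta^{-1})$ values of $E$ and multiply by $N$. The result is $\lesssim N^2\eta/W^2=\sqrt N/W$.
\end{proof}

\section{Bounds on the drift and martingale terms}\label{sec:drift}
We prove Proposition \ref{prop:key}. Fix an admissible $t$ and indices $a,b$, and let $\mathbf 1_a$ be the $a$-th coordinate vector. Put $\varphi=\Theta_t\mathbf 1_a$ and $\psi=\Theta_t\mathbf 1_b$. In this section the running time is $s\leq t$. All quantities without a time index, including $\sigma$ and $\eta$, are taken at time $s$. We write $h=t-s\leq\sigma$. Thus $U_{s,t}\mathbf 1_a=\mathbf 1_a+h\varphi$. Define
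\begin{equation}\label{eq:Z}
Z_s:=\langle\mathbf 1_a+h\varphi,\ \cE(\mathbf 1_b+h\psi)\rangle-h^2\sum_u\varphi_u\psi_ue_u.
\end{equation}
Then $Z_0=0$ and $Z_t=(\cE_t)_{ab}$. By \eqref{eq:ward}, the coefficient of $h^2$ does not change when constants are added to $\varphi$ and $\psi$. This lets us recenter both functions at the site where the noise acts.

For vectors $f,g$, put $P(f):=\sum_yf_yP_y$, and let $fg$ be their pointwise product. Define
\begin{gather*}
Y(f,g):=GP(g)G^*P(f)G-\frac{GP(fg)G}{2i\eta},\qquad Y^u:=Y(\varphi-\varphi_u,\psi-\psi_u),\\
\varphi^{\cE}_u:=\sum_y\cE_{yu}(\varphi_y-\varphi_u),\qquad\psi^{\cE}_u:=\sum_y\cE_{uy}(\psi_y-\psi_u).
\end{gather*}

\begin{lemma}\label{lem:cancel}
We have
\begin{align}
dZ_s={}&dX_{ab}+h\langle\varphi,dX\mathbf 1_b\rangle+h\langle\mathbf 1_a,dX\psi\rangle+h^2\Big(d\widehat\cM+2\re\sum_uD_u\Tr(P_uY^u)\,ds\Big)\label{eq:dZ1}\\
&+\Big((\cE^2)_{ab}+h\langle\varphi,\cE^2\mathbf 1_b\rangle+h\langle\mathbf 1_a,\cE^2\psi\rangle+h^2\langle\varphi^\cE,\psi^\cE\rangle\Big)ds\label{eq:dZ2}\\
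&+h\sum_ue_u(\Theta_{au}\psi_u+\varphi_u\Theta_{ub})\,ds.\label{eq:dZ3}
\end{align}
Here $\widehat\cM$ is a martingale whose quadratic variation has rate at most $4\sum_u\|P_u^{1/2}Y^uP_u^{1/2}\|_\HS^2$.
\end{lemma}
\begin{proof}
The first term of \eqref{eq:Z} has differential $\langle\mathbf 1_a+h\varphi,(\cE^2ds+dX)(\mathbf 1_b+h\psi)\rangle$. The second, with its sign, has differential
\[
(2h-h^2/\sigma)\sum_u\varphi_u\psi_ue_u\,ds-h^2\eta^{-1}\im\Tr(dJ\,GP(\varphi\psi)G).
\]
Set aside the first three terms of \eqref{eq:dZ1} and of \eqref{eq:dZ2}. With $Y=Y(\varphi,\psi)$, what remains of $dZ_s$ is
\begin{equation}\label{eq:rest}
2h^2\re\Tr(dJ\,Y)+h^2\sum_u(e_u\varphi_u+\varphi_u^\cE)(e_u\psi_u+\psi_u^\cE)\,ds+(2h-h^2/\sigma)\sum_u\varphi_u\psi_ue_u\,ds.
\end{equation}
The Ward identity gives $Y(f,1)=-G^*P(f)G/(2i\eta)$ and $Y(1,g)=-GP(g)G^*/(2i\eta)$. So for every $u$,
\[
Y=Y^u-\frac{\psi_uG^*P(\varphi-\varphi_u)G+\varphi_uGP(\psi)G^*}{2i\eta}.
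\]
The fraction is anti-Hermitian. Hence $Y+Y^*=Y^u+(Y^u)^*$ for every $u$. This proves the claim about $d\widehat\cM:=-\Tr(dH(Y+Y^*))$.

Define $\varphi^\Theta,\psi^\Theta$ like $\varphi^\cE,\psi^\cE$, with $\Theta=\Theta_s$ in place of $\cE$. Since $2\re(D_u/(2i\eta))=e_u$,
\[
2\re[D_u\Tr P_u(Y-Y^u)]=-e_u\big[\varphi_u\psi_u(\sigma^{-1}+e_u)+\psi_u(\varphi_u^\Theta+\varphi_u^\cE)+\varphi_u(\psi_u^\Theta+\psi_u^\cE)\big].
\]
Insert this into \eqref{eq:rest}. The terms of second order in $\cE$ and $e$ cancel, except for $h^2\langle\varphi^\cE,\psi^\cE\rangle$. The remaining coefficient of $e_u$ is
\[
2h(1-h/\sigma)\varphi_u\psi_u-h^2(\psi_u\varphi_u^\Theta+\varphi_u\psi_u^\Theta).
\]
Finally, $\Theta_s(\mathbf 1_a+h\varphi)=\varphi$ gives $h\varphi_u^\Theta=(1-h/\sigma)\varphi_u-\Theta_{au}$, and likewise for $\psi$. So this coefficient is the one in \eqref{eq:dZ3}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
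Let $2\leq p\leq p_0(t)$. We show that every term in Lemma \ref{lem:cancel} satisfies, in $L^p$,
\begin{equation}\label{eq:target}
\text{drift}\lesssim\frac{\sqrt p}{\sigma M_sM_t},\qquad\text{rate of quadratic variation}\lesssim\frac1{\sigma M_sM_t^3}.
\end{equation}
By BDG and \eqref{eq:scales}, this implies
\begin{equation}\label{eq:Zbound}
\|Z_s\|_p\lesssim\sqrt p\,M_t^{-2}(M_t/M_s)^{1/2},
\end{equation}
and the case $s=t$ is the proposition. Sums are estimated term by term, using H\"older's inequality, \eqref{eq:sums}, and Lemmas \ref{lem:apriori} and \ref{lem:sharp}. By Lemma \ref{lem:theta}, both $\varphi$ and $\psi$ satisfy
\begin{equation}\label{eq:phi}
\max_u|\varphi_u|\lesssim M_t^{-1},\qquad\sum_u(\varphi_{u+d}-\varphi_u)^2\lesssim\frac{(1+|d|/\ell_s)^2}{\sigma M_t}.
\end{equation}

\emph{The term $dX_{ab}$.} Corollary \ref{cor:noise} gives drift $\lesssim\sqrt p\,\sigma^{-1}M_s^{-2}$ and rate $\lesssim\sigma^{-1}M_s^{-4}$. These suffice, since $M_s\geq M_t$.

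\emph{The terms of \eqref{eq:dZ1} with one factor $h$.} The two are alike. Write $\langle\mathbf 1_a,dX\psi\rangle=2\re\Tr(dJ\,F)$, with $F=GP(\psi)G^*P_aG$. By \eqref{eq:blocks} and $\|P_u^{1/2}G\|_\HS^2=\sum_yT_{uy}$,
\[
\|P_u^{1/2}FP_u^{1/2}\|_\HS^2\lesssim\frac{\Lambda_u\Lambda_aT_{au}}{\sigma^2M_t^2},\qquad|\Tr(P_uF)|\lesssim\frac1{M_t}\Big(\frac{\Lambda_aT_{au}}{\sigma}\sum_yT_{uy}\Big)^{1/2}.
\]
The first bound gives rate $\lesssim\sigma^{-1}M_s^{-2}M_t^{-2}$. By Cauchy--Schwarz and \eqref{eq:sums}, $\sum_u\|T_{au}\|_{p_2}^{1/2}\lesssim M_s^{1/2}/\sigma$. So the second gives drift $\lesssim h\sqrt p\,M_s^{-1}M_t^{-1}\sigma^{-2}$.

\emph{The term of \eqref{eq:dZ1} with $h^2$.} Let $f=\varphi-\varphi_u$ and $g=\psi-\psi_u$. As diagonal matrices, $P(f)^2\leq P(f^2)$ and $P(fg)^2\leq P(f^2)P(g^2)$. Hence
\[
Y^u=\eta^{-1}GP(g^2)^{1/2}\,O\,P(f^2)^{1/2}G\qquad\text{for some $O$ with }\|O\|_\op\leq2.
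\]
Put $x_u:=\sum_y\widetilde T_{uy}(f_y^2+g_y^2)$. This bounds both $\|P_u^{1/2}GP(g^2)^{1/2}\|_\HS^2$ and $\|P(f^2)^{1/2}GP_u^{1/2}\|_\HS^2$. Using also \eqref{eq:blocks}, we get
\[
|\Tr(P_uY^u)|\lesssim\frac{x_u}\sigma,\qquad\|P_u^{1/2}Y^uP_u^{1/2}\|_\HS^2\lesssim\frac{\Lambda_ux_u}{\sigma^3M_t^2}.
\]
By translation invariance, \eqref{eq:sums} and \eqref{eq:phi}, we have $\sum_u\|x_u\|_{p_2}\lesssim\sigma^{-2}M_t^{-1}$. The drift is therefore $\lesssim h^2\sqrt p\,\sigma^{-3}M_s^{-1}M_t^{-1}$, and the rate is $\lesssim h^4\sigma^{-5}M_s^{-1}M_t^{-3}$.

\emph{The terms \eqref{eq:dZ2}.} By \eqref{eq:sums}, the first is $\lesssim\sigma^{-1}M_s^{-2.9}$, and the next two are $\lesssim\sigma^{-1}M_s^{-1.8}M_t^{-1}$. For the last, note that $\|\varphi_u^\cE\|_{p_2}\leq\sum_d\varepsilon_d|\varphi_{u+d}-\varphi_u|$. Minkowski's inequality and \eqref{eq:phi} give $\sum_u\|\varphi_u^\cE\|_{p_2}^2\lesssim\sigma^{-3}M_s^{-1.8}M_t^{-1}$, and the same holds for $\psi^\cE$. So this term is also $\lesssim\sigma^{-1}M_s^{-1.8}M_t^{-1}$.

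\emph{The term \eqref{eq:dZ3}.} Use $\|e_u\|_p\lesssim\sqrt p/(\sigma M_s)$ and $\sum_u\Theta_{au}=\sigma^{-1}$.

This proves \eqref{eq:target} in every case.\qed

\section{Fluctuations and optimality}\label{sec:ref}
\subsection{Concentration of longer loops}
For Theorem \ref{thm:clt} we need the quadratic variations to concentrate. They are sums of loops of length at most six. Put $\upsilon(d):=(M\|\widetilde T_{0d}\|_{p_2})^{1/12}$. In a loop of length $2\leq n\leq6$, we may estimate any two blocks in the Hilbert--Schmidt norm and the rest in the operator norm. This gives the first of the bounds
\begin{equation}\label{eq:size}
\|\cL\|_{8}\lesssim M^{1-n}\prod_{i=1}^n\upsilon(a_i-a_{i+1}),\qquad\upsilon\lesssim1,\qquad\sum_d(1+|d|/\ell)^3\upsilon(d)\lesssim\ell.
\end{equation}
The other two follow from Lemma \ref{lem:apriori}, and from \eqref{eq:sums} with H\"older's inequality.

\begin{lemma}\label{lem:conc}
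Let $n\leq6$ and $M_t\to\infty$. Then $\|\cL-\E\cL\|_2=\mathrm o(M^{1-n})$, uniformly in the indices. If also $n\geq2$, $\sigma_t\to0$ and every $G_i$ equals $G$, then $\|\cL\|_2=\mathrm o(M^{1-n})$.
\end{lemma}

By \eqref{eq:size}, these bounds extend to $L^4$. They may also be summed over all but one of the indices, at the cost of a factor $\ell$ for each summed index.

\begin{proof}
For $n\leq2$, use Lemma \ref{lem:sharp}, Proposition \ref{prop:key} and $|\Theta^+_{ab}|\lesssim W^{-1}\leq\sqrt\sigma/M$. Call the position $i$ a \emph{turn} if one of $G_i,G_{i+1}$ is $G$ and the other is $G^*$. We induct on the number of turns, and for a given number of turns on $n$. Let $n\geq3$.

In \eqref{eq:loop}, a cyclically adjacent pair acts on the index between its members by $T$, its transpose, $T^+$, or $\overline{T^+}$. By \eqref{eq:sums}, we may replace these matrices by $\Theta$, $\Theta^+$ or $\overline{\Theta^+}$, at a cost $\mathrm o(\sigma^{-1}M^{1-n})$ in $L^2$. Any other pair gives a product of two shorter loops, neither with more turns than $\cL$. By induction, its sum over $u$ is deterministic up to $\mathrm o(\sigma^{-1}M^{1-n})$. The terms $\Omega$ and $\cM$ are negligible by Corollary \ref{cor:noise}.

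Fix a large $L$, and define $s$ by $\sigma_s=\min\{1,L\sigma_t\}$. Constants below do not depend on $L$, but the $\mathrm o(\cdot)$ terms may. By Duhamel's formula,
\[
\cL_t=(U^{(1)}\otimes\dots\otimes U^{(n)})\cL_s+\text{a deterministic term}+\mathrm o(M_t^{1-n}).
\]
At a turn, $U^{(i)}=\Id+h\Theta_t$ with $h=t-s$. Elsewhere $U^{(i)}$ has bounded absolute row sums. If $s=0$, then $\cL_s$ is deterministic and we are done. Otherwise expand the product, and consider a term in which $h\Theta_t$ acts on $j$ of the indices $x_1,\dots,x_n$ of $\cL_s$. Write $\varphi^i=\Theta_t\mathbf 1_{a_i}$. By Lemma \ref{lem:theta},
\begin{equation}\label{eq:holder}
|\varphi^i_x|\lesssim M_t^{-1},\qquad|\varphi^i_x-\varphi^i_y|\lesssim M_t^{-1}L^{-3/8}(1+|x-y|/\ell_s).
\end{equation}
We combine this with \eqref{eq:size} at time $s$. There are three cases.
\begin{itemize}
\item If $j\leq n-2$, the term is $\lesssim(h\ell_s/M_t)^jM_s^{1-n}\leq L^{-1/2}M_t^{1-n}$.
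\item If $j=n-1$, let $x_1$ be the remaining index. Replace each $\varphi^i_{x_i}$ by $\varphi^i_{x_1}$. The cost is $\lesssim L^{-3/8}M_t^{1-n}$, and the new coefficient depends only on $x_1$.
\item If $j=n$, there are $n\geq4$ turns. For $i\geq2$, write $\varphi^i_{x_i}=\varphi^i_{x_1}+(\varphi^i_{x_i}-\varphi^i_{x_1})$ and expand. Since $h\sum_x\varphi^1_x\leq L$, the terms with at least three differences are $\lesssim L\cdot L^{-9/8}M_t^{1-n}$. Each other coefficient depends on $x_1$ and at most two more indices.
\end{itemize}
In the last two cases, use $\sum_xP_x=\Id$ to sum out the indices absent from the coefficient. By the Ward identity, a product of $k$ factors $G$ or $G^*$ is a bounded linear combination of the matrices $\eta_s^{i-k}G^i$ and $\eta_s^{i-k}(G^*)^i$, $1\leq i\leq k$. Reinsert $\sum_xP_x$ inside these powers. We obtain sums of loops of length at most $n$. They have no turns in the second case and at most two in the third, so they have fewer turns than $\cL$. By induction, these terms fluctuate by $\mathrm o(M_t^{1-n})$.

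Thus $\limsup M_t^{n-1}\|\cL_t-\E\cL_t\|_2\lesssim L^{-1/8}$, and we let $L\to\infty$. For the last claim of the lemma, only $j=0$ occurs, and the products of shorter loops are negligible by induction on $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}
Write $z=z_t$. Fix $1\ll L\ll L'$, and define $s'\leq s$ by $\sigma_s=\min\{1,L\sigma_t\}$ and $\sigma_{s'}=\min\{1,L'\sigma_t\}$. All errors below are in $L^2$. By \eqref{eq:duh} and \eqref{eq:Z},
\[
(\cE_t)_{ab}=Z_s+\frac{(t-s)^2}{\eta_s}\sum_u\varphi_u\psi_u\im D_{s,u}+\int_s^t\big[U_{r,t}\big((\cE_r^2+\Omega_r)dr+d\cM_r\big)U_{r,t}\big]_{ab}.
\]
By \eqref{eq:Zbound}, $Z_s=\mathrm O(L^{-1/4}M^{-2})$. By \eqref{eq:sums}, the contribution of $\cE^2$ is $\mathrm o(M^{-2})$. In $\Omega_{xy}=2\re\sum_uD_u\Tr(P_uGP_yG^*P_xG)$, replace each loop by its mean. By Lemma \ref{lem:conc}, the total cost is $\mathrm o(M^{-2})$. The terms containing $D$ are now linear in $D$, with deterministic coefficients of total mass $\mathrm O_L(M^{-1})$. By \eqref{eq:duhD}, for $r\in[s,t]$ and in each entry,
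\[
D_r=\int_{s'}^rU^+_{r',r}\,d\cM^1_{r'}+\mathrm O((L')^{-1/2}M^{-1})+\mathrm o(M^{-1}).
\]
By the stochastic Fubini theorem, $\xi=\cN+\mathrm O(L^{-1/4})+\mathrm O_L((L')^{-1/2})+\mathrm o(1)$, where
\[
\cN=\re\int_{s'}^t\Big(M\sum_x\alpha_x(r)\,d\cM^1_{r,x}+M^2\sum_{x,y}\beta_{xy}(r)\,d\cM_{r,xy}\Big).
\]
Here $\alpha(r)$ and $\beta(r)$ are deterministic, with $\ell^1$ norms $\mathrm O_L(1)$.

Consider the martingales of two loops of lengths $n,n'\leq2$. The rate of their covariation is a sum over $u$ of $\mathrm O(1)$ loops of length $n+n'+2$, in which $u$ appears twice. By \eqref{eq:size} and Lemma \ref{lem:conc}, it is $\mathrm O(\sigma^{-1}M^{-n-n'})$ and fluctuates by $\mathrm o(\sigma^{-1}M^{-n-n'})$. So $\E\cN^2$ is bounded, and the quadratic variation of $\cN$ equals $\E\cN^2+\mathrm o(1)$. The central limit theorem for continuous martingales gives $\E e^{i\cN}-e^{-\E\cN^2/2}\to0$. Let $L'\to\infty$ and then $L\to\infty$. This proves the first assertion.

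For the second, $M\asymp N\sigma_t$ and $\sum_{a,b}(\cE_t)_{ab}=\eta_t^{-1}\im\sum_aD_{t,a}$. So we must show that $\|\im\sum_aD_{t,a}\|_2\gtrsim\sigma_t^{-1}$. This is the order predicted by the Altshuler--Shklovskii formula; see \cite{EK2}. By \eqref{eq:sde}, \eqref{eq:sums}, Lemmas \ref{lem:sharp} and \ref{lem:stable}, and $\sigma_t\to0$,
\[
\sum_aD_{t,a}=\cN'+\mathrm O(L^{-1/2}\sigma_t^{-1})+\mathrm o(\sigma_t^{-1}),\qquad\cN':=-\int_s^t\Tr(G_r^2\,dH_r).
\]
The last claim of Lemma \ref{lem:conc} gives $\E(\cN')^2=\int_s^t\sum_u\E\Tr(P_uG_r^2P_uG_r^2)\,dr=\mathrm o(\sigma_t^{-2})$. On the other hand,
\[
\E|\cN'|^2=N\int_s^t\E\|P_0^{1/2}G_r^2P_0^{1/2}\|_\HS^2\,dr=N\int_s^tr^{-2}\,(\partial_z\partial_{\bar z}\E T_{00})(z_r)\,dr.
\]
Both $\E T_{00}(z)$ and $\Theta_{00}(z)=\sum_{j\geq1}|m(z)|^{2j}(S^j)_{00}$ are squared norms of holomorphic maps into a Hilbert space, and both are $\lesssim M^{-1}$. By Cauchy's estimates, their third derivatives are $\lesssim\eta^{-3}M^{-1}$. Their difference is $\lesssim M^{-2}$ by Theorem \ref{thm:qd}, applied with $\kappa/2$. Finite differences of step $\eta M^{-1/3}$ then bound the second derivatives of the difference by $\mathrm O(\eta^{-2}M^{-4/3})=\mathrm o(N^{-1}\eta^{-3})$. Since $(S^j)_{00}\geq N^{-1}$ and $|m'(z)|\asymp1$,
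\[
\partial_z\partial_{\bar z}\Theta_{00}\geq N^{-1}|m'(z)|^2\sum_jj^2|m(z)|^{2j-2}\gtrsim N^{-1}\eta^{-3}.
\]
Keeping only the times with $\sigma_r\leq2\sigma_t$, we get $\E|\cN'|^2\gtrsim\sigma_t^{-2}$, with a constant independent of $L$. Hence $\E(\im\cN')^2\gtrsim\sigma_t^{-2}$. It remains to take $L$ large.\qed

\subsection{Proof of Theorem \ref{thm:iff}}\label{sec:conv}
We have $\sum_{a,b}\Theta_{ab}=N\im m(z)/\eta$ and $\sum_{a,b}T_{ab}=\im\Tr G(z)/\eta$. If $W^2/N\to\infty$, Theorem \ref{thm:qd} bounds the mean of the ratio by $\mathrm O(N\eta M^{-2})=\mathrm O(N/W^2)$.

Conversely, suppose that the ratio tends to $0$ while $W^2/N$ stays bounded along a subsequence. We may assume that $y_N:=N\eta\to y\in[0,\infty)$. Put $x_\alpha=N(\lambda_\alpha-E)$ and
\[
f_N(x):=\frac1N\im\Tr G(z+x/N)=\sum_\alpha\frac{y_N}{(x_\alpha-x)^2+y_N^2}.
\]
Then $f_N(0)\to\varrho:=\frac12\sqrt{4-E^2}>0$ in probability. The law of $H-(x/N)\Id$ has a density with respect to that of $H$. The second moment of this density is $\exp(x^2/(NS_{00}))\leq e^{C_0x^2}$. So $f_N(x)\to\varrho$ in probability for every fixed $x\in\mathbb R$.

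We use the Wegner estimate \cite[Theorem 2]{PSSS}. It states that a fixed $N\times N$ Hermitian matrix, plus a direct sum of independent GUE blocks of sizes $N_j$ with entries of variance $1/N_j$, has on average at most $CN|\mathcal I|$ eigenvalues in any interval $\mathcal I$. Split the sites into intervals of lengths between $n_0/2$ and $n_0$. By \eqref{eq:model}, $H$ is a constant multiple of such a direct sum, plus an independent matrix. Hence the points $x_\alpha$ have bounded intensity.

If $y=0$, there is no point in $[-\varepsilon,\varepsilon]$ with probability $1-\mathrm O(\varepsilon)$. The other points contribute $\mathrm O(y_N/\varepsilon)$ to $\E f_N(0)$. So $f_N(0)\to0$ in probability, a contradiction.

If $y>0$, pass to a subsequence along which the points converge in law to a point process $\mathcal X$. Bounded intensity controls the tails of the sum. So $f_N(x)$ converges in law to $f(x)=\sum_{x'\in\mathcal X}y/((x'-x)^2+y^2)$. Almost surely, $f(x)=\varrho$ for all rational $x$. But $f$ is meromorphic on $\mathbb C$, with poles at $x'\pm iy$ for each $x'\in\mathcal X$. It can be constant only if $\mathcal X$ is empty, and then $f=0$. This is again a contradiction.\qed

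\appendix
\section{Auxiliary diffusion estimates}\label{sec:aux}
Let $\widehat S(k)$, for $k\in\frac{2\pi}N\Z\cap(-\pi,\pi]$, be the eigenvalues of $S$. We may assume that $W$ is large, since $W\geq M_t$. As $S$ is a square and satisfies \eqref{eq:model},
\begin{equation}\label{eq:fourier}
0\leq\widehat S\leq1,\qquad1-\widehat S(k)\gtrsim\min\{1,W^2k^2\},\qquad N^{-1}\sum_k\widehat S(k)=S_{00}\lesssim W^{-1}.
\end{equation}

\begin{lemma}\label{lem:theta}
Let $\varphi=\Theta_t\mathbf 1_a$. Then $0\leq\varphi_x\lesssim M_t^{-1}e^{-c|x-a|/\ell_t}$, and
\[
\sum_x(\varphi_{x+d}-\varphi_x)^2\lesssim\frac{1+|d|^2/W^2}{M_t},\qquad|\varphi_{x+d}-\varphi_x|\lesssim\frac{[\sqrt{\sigma_t}(1+|d|/W)]^{3/4}}{M_t}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:fourier}, the entries of $S^j$ are $\lesssim N^{-1}+W^{-1}j^{-1/2}$. A walk from $0$ to $d$ travels at least $|d|/2$ in one of its two halves. Apply Hoeffding's inequality to that half, and the uniform bound to the other. This gives
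\[
(S^j)_{0d}\lesssim(N^{-1}+W^{-1}j^{-1/2})e^{-c|d|^2/(jW^2)}.
\]
Sum against $t^{j-1}$, using $\sigma j+|d|^2/(jW^2)\geq2|d|\sqrt\sigma/W$. This proves the first bound; when $\ell_t=N$, its exponential factor is of order one.

Next, $|e^{ikd}-1|^2\lesssim(1+|d|^2/W^2)(1-t\widehat S(k))$. By Parseval's identity, the sum of squares is therefore $\lesssim(1+|d|^2/W^2)(\Theta_t)_{00}$.

Finally, $|\varphi_{x+d}-\varphi_x|\leq N^{-1}\sum_{k\neq0}|e^{ikd}-1|\,\widehat S/(1-t\widehat S)$. The modes $|k|>W^{-1}$ contribute $\lesssim W^{-1}\leq\sqrt\sigma/M_t$. The others contribute
\[
\lesssim(|d|/W)^{3/4}\int_{\mathbb R}(\sigma+W^2k^2)^{-5/8}dk\lesssim\frac{(|d|\sqrt\sigma/W)^{3/4}}{W\sqrt\sigma}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:stable}
We have $\sum_b|(\Theta_t^+)_{ab}|\lesssim1$ and $|(\Theta_t^+)_{ab}|\lesssim W^{-1}$.
\end{lemma}
\begin{proof}
We follow an argument from \cite{BYYY}. It suffices to bound $(1-\zeta S)^{-1}$ on $\ell^\infty$, where $\zeta=tm^2$. This is clear for $t\leq\frac12$, so let $t>\frac12$. Put $F=(1+\zeta S)/2$. The argument of $\zeta$ is bounded away from $0$ modulo $2\pi$. Hence
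\[
|2S_{xy}+\zeta(S^2)_{xy}|\leq2S_{xy}+(S^2)_{xy}-c\min\{S_{xy},(S^2)_{xy}\}.
\]
By \eqref{eq:model}, the minimum is $\gtrsim W^{-1}$ for $|x-y|\leq W/C_0$. So $F^2$ has norm at most $1-c'$ on $\ell^\infty$. Now use $(1-\zeta S)^{-1}=\frac12\sum_{j\geq0}F^j$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BYYY} P.~Bourgade, F.~Yang, H.-T.~Yau and J.~Yin. Random band matrices in the delocalized phase, II. \emph{J. Stat. Phys.} 174, 2019.
\bibitem{BYY} P.~Bourgade, H.-T.~Yau and J.~Yin. Random band matrices in the delocalized phase, I. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{CMS} C.~Cacciapuoti, A.~Maltsev and B.~Schlein. Bounds for the Stieltjes transform and the density of states of Wigner matrices. \emph{Probab. Theory Related Fields} 163, 2015.
\bibitem{CMI} G.~Casati, L.~Molinari and F.~Izrailev. Scaling properties of band random matrices. \emph{Phys. Rev. Lett.} 64, 1990.
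\bibitem{Dr} R.~Drogin. Localization of one-dimensional random band matrices. Preprint, 2025.
\bibitem{DY} S.~Dubova and K.~Yang. Quantum diffusion and delocalization in one-dimensional band matrices via the flow method. arXiv:2412.15207.
\bibitem{EK} L.~Erd\H{o}s and A.~Knowles. Quantum diffusion and eigenfunction delocalization in a random band matrix model. arXiv:1002.1695.
\bibitem{EK2} L.~Erd\H{o}s and A.~Knowles. The Altshuler--Shklovskii formulas for random band matrices I, II. arXiv:1309.5106, 1309.5107.
\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T.~Yau and J.~Yin. Delocalization and diffusion profile for random band matrices. arXiv:1205.5669.
\bibitem{ER} L.~Erd\H{o}s and V.~Riabov. The zigzag strategy for random band matrices. arXiv:2506.06441.
\bibitem{FYY} J.~Fan, F.~Yang and J.~Yin. A block reduction method for random band matrices with general variance profiles. arXiv:2507.11945.
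\bibitem{FZ} J.~Fan and G.~Zou. Poisson statistics of one-dimensional random band matrices. arXiv:2609.23389.
\bibitem{FM} Y.~Fyodorov and A.~Mirlin. Scaling properties of localization in random band matrices: a $\sigma$-model approach. \emph{Phys. Rev. Lett.} 67, 1991.
\bibitem{GR} P.~Ghosal and G.~Remy. Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices. arXiv:2611.15085.
\bibitem{HKS} U.~Haagerup, T.~Kemp and R.~Speicher. Resolvents of $R$-diagonal operators. \emph{Trans. Amer. Math. Soc.} 362, 2010.
\bibitem{LY} X.~Lai and F.~Yang. Localization lengths for two-dimensional random band matrices: exponential lower bounds. arXiv:2609.24426.
\bibitem{PSSS} R.~Peled, J.~Schenker, M.~Shamis and S.~Sodin. On the Wegner orbital model. arXiv:1608.02922.
\bibitem{vSW} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.} 24, 2019.
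\bibitem{YY} H.-T.~Yau and J.~Yin. Delocalization of one-dimensional random band matrices. arXiv:2501.01718.
\end{thebibliography}
\end{document}
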